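\documentclass{amsart}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Weak solutions in $L^\infty_tL^n_x$]{Smoothness and nonuniqueness for weak solutions\\ of the Navier--Stokes equations in $L^\infty_tL^n_x$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space $L^\infty_tL^n_x$ is the endpoint of the Ladyzhenskaya--Prodi--Serrin scale for the Navier--Stokes equations in dimension $n$. Weak solutions in this space, with no hypothesis on their gradient, are known to be unique when $n\geq4$. We settle the two remaining dimensions.

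When $n=3$ such solutions are unique and smooth. More generally, the hypothesis of finite dissipation can be removed from the local regularity theorem of Escauriaza, Seregin and \v Sver\'ak. The proof combines a category argument with the contraction method used by Christ and Xue, and by Flock, for critical Euler--Lagrange equations.

When $n=2$ uniqueness fails, even for solutions that are continuous in time. Every divergence free field in $L^2$ is the initial value of infinitely many weak solutions in $C_tL^2_x$.
\end{abstract}

\maketitle

\section{Introduction}

Integrability conditions which force a weak solution of the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu-\Delta u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0
\end{equation}
to be unique go back to Ladyzhenskaya, Prodi and Serrin. Fabes, Jones and Rivi\`ere \cite{FJR} showed that uniqueness holds in $L^s_tL^r_x$ when $2/s+n/r\leq1$ and $n<r<\infty$, with no assumption on $\nabla u$. This paper concerns the endpoint $(s,r)=(\infty,n)$.

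For $n\geq3$, uniqueness in the smaller class $C_tL^n_x$ is due to Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT}; see also \cite{LM,Mon}. Lions and Masmoudi \cite{LM} removed the continuity in time when $n\geq4$, in which case $u\otimes u$ is locally square integrable. When $n=3$, solutions in $L^\infty_tL^3_x$ are unique by Kozono and Sohr \cite{KS} and smooth by Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, provided that they also lie in the energy class, so that $\nabla u\in L^2_{t,x}$. The work of Buckmaster and Vicol \cite{BV}, who proved nonuniqueness in $C_tL^2_x(\T^3)$, shows that weak solutions can behave very differently without that assumption.

When $n=2$, each initial value in $L^2$ has exactly one solution in the energy class \cite{LP}. This is the Leray solution, and it is smooth for $t>0$. Outside that class, Cheskidov and Luo proved nonuniqueness in $L^s_tL^\infty_x$ for $s<2$ \cite{CL22} and in $C_tL^r_x$ for $r<2$ \cite{CL23}. Luo and Qu \cite{LQ} reached $C_tL^2_x$ when $-\Delta$ is replaced by $(-\Delta)^\alpha$ with $\alpha<1$. All of these results are supercritical. Coiculescu and Palasek \cite{CP} obtained nonuniqueness at critical regularity in three dimensions, for data in the larger space $BMO^{-1}$.

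To our knowledge, uniqueness in $L^\infty_tL^n_x$ has remained open for $n=2$ and $n=3$. The answers turn out to be opposite.

\begin{thm}\label{thm:cauchy}
Let $u_0\in L^n(\R^n)$ be divergence free and let $0<T<\infty$.
\begin{enumerate}
\item If $n=3$, then \eqref{NS} has at most one weak solution in $L^\infty(0,T;L^3(\R^3))$ with initial value $u_0$. Such a solution belongs to $C([0,T);L^3)$ and is smooth for $t>0$.
\item If $n=2$, then \eqref{NS} has infinitely many weak solutions in $C([0,T];L^2(\R^2))$ with initial value $u_0$. The same is true on $\T^2$.
\end{enumerate}
\end{thm}

Part (2) contradicts a statement which is sometimes quoted as known, for instance in \cite{CL23}, namely that planar weak solutions are unique in $C_tL^2_x$. The arguments which prove this for $n\geq3$ meet a forbidden endpoint when $n=2$; see Remark \ref{rmk:two}. The nonuniqueness theorems of \cite{CL22,CL23} are not affected.

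Our starting point is the way in which Christ and Xue \cite{CX} and Flock \cite[Section 5]{F} gain extra decay for solutions of a scale invariant Euler--Lagrange equation. They split the solution into a part which is small in the critical norm and a part which is well behaved. The equation then becomes a fixed point problem which is contractive in each of two nested spaces, so the solution lies in the smaller one. A related device is due to Brezis and Kato \cite{BK}. In Section \ref{sec:extra} this argument shows that a solution lies in $L^4_{\loc}$ as soon as it is the sum of a small element of $L^\infty_tL^3_x$ and an element of $L^4_{t,x}$.

In \cite{CX,F} the splitting is obtained by truncation. A bounded family $\{u(t)\}\subset L^3$ cannot be truncated uniformly, and the new step is to obtain the splitting from the equation. By Baire's theorem, if there are singular points, then near one of them $u(t)$ is essentially small at every singular time. On each of the remaining time intervals we compare $u$ with the small solution which starts at the left endpoint. Such comparisons were used by Jia and \v Sver\'ak \cite{JS} and by Barker and Prange \cite{BP}. Here the error is bounded by the length of the interval, so the errors can be summed.

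In the plane the bilinear estimate behind the contraction fails by a logarithm, and we use this logarithm to construct solutions. For the semilinear heat equation, a similar loss underlies the nonuniqueness found by Ni and Sacks \cite{NiS} and Terraneo \cite{Ter}. For \eqref{NS} there is an additional cancellation: the Stokes flow $V$ driven by a stationary point stress has an isotropic Reynolds stress $\int V\otimes V$, which the pressure absorbs. We break the symmetry by moving the point along a line, on a path of H\"older exponent exactly $1/2$. The resulting flows are used in a convex integration scheme, whose general form comes from De Lellis and Sz\'ekelyhidi \cite{DS} and from \cite{BV}. Concentrated moving building blocks of other kinds appear in \cite{CL23,BCK}.

\subsection*{Definitions and Notations}
We write $(f\otimes g)_{ij}=f_ig_j$, $(\dv F)_i=\partial_jF_{ij}$ and $F:\nabla\varphi=F_{ij}\partial_j\varphi_i$. A \emph{cylinder} is the product of a bounded open time interval and an open ball.

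Let $Q\subset\R\times\R^n$ be open. A real vector field $u\in L^2_\loc(Q)$ is a \emph{weak solution} in $Q$ if $\dv u=0$ and
\begin{equation}\label{weak}
\iint u\cdot(\partial_t\varphi+\Delta\varphi)+(u\otimes u):\nabla\varphi\;dx\,dt=0
\end{equation}
for every divergence free $\varphi\in C_c^\infty(Q)$. A weak solution \emph{with initial value $u_0$} is defined in the same way, with $\varphi\in C_c^\infty([0,T)\times\R^n)$ and with $\int u_0\cdot\varphi(0)\,dx$ added to the left side. Neither an energy inequality nor any condition on $\nabla u$ is imposed.

\subsection*{Results}
Both parts of Theorem \ref{thm:cauchy} are deduced from local statements.

\begin{thm}\label{main3}
Let $Q\subset\R\times\R^3$ be a cylinder and let $u\in L^\infty_tL^3_x(Q)$ be a weak solution in $Q$. Then $u\in L^4_\loc(Q)$ and $\nabla u\in L^2_\loc(Q)$. If \eqref{NS} holds with a pressure $p\in L^{3/2}_\loc(Q)$, then $u$ is locally H\"older continuous in $Q$.
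\end{thm}

\begin{thm}\label{main2}
Let $Q\subset\R\times\R^2$ be a cylinder, let $U$ be a continuous vector field on $Q$, and let $\epsilon>0$. There is a divergence free $z\in C(\R;L^2(\R^2))$ with compact support in $Q$ such that $0<\sup_t\|z(t)\|_{L^2}\leq\epsilon$ and
\begin{equation}\label{zeq}
\iint z\cdot(\partial_t\varphi+\Delta\varphi)+(U\otimes z+z\otimes U+z\otimes z):\nabla\varphi\;dx\,dt=0
\end{equation}
for every smooth divergence free $\varphi$ on $Q$, compactly supported or not.
\end{thm}

To obtain Theorem \ref{thm:cauchy}(2), let $U$ be the Leray solution and let $Q$ be a small cylinder in $\{0<t<T\}$. By \eqref{zeq}, $U+z$ is a weak solution with the same initial value. Letting $\epsilon\to0$ gives infinitely many such solutions.

\begin{rmk}
With $U=0$, Theorem \ref{main2} gives a nonzero weak solution in $C_tL^2_x$ with compact support in space and time. It cannot lie in the uniqueness class $L^4_{t,x}$. Thus Theorem \ref{main3} has no planar analogue.
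\end{rmk}

In three dimensions we use the following known results.
\begin{enumerate}
\item[(K)] (Kato \cite{Kato}.) A divergence free $a_0\in L^3(\R^3)$ generates a mild solution $a\in C([0,T^*);L^3)$ on a maximal interval. It is smooth, and bounded on compact time intervals in $(0,T^*)$. Its pressure is $R_iR_j(a_ia_j)$, where the $R_i$ are the Riesz transforms. If $\|a_0\|_3$ is below an absolute constant, then $T^*=\infty$ and $\sup_t\|a(t)\|_3\leq C\|a_0\|_3$.
\item[(E1)] (\cite[Theorem 1.4]{ESS}.) If $(u,p)$ solves \eqref{NS} in the sense of distributions in a cylinder, with $u\in L^\infty_tL^3_x$, $\nabla u\in L^2$ and $p\in L^{3/2}$, then $u$ is locally H\"older continuous there.
\item[(E2)] (\cite{ESS}, in the form given in \cite{GKP}.) If $T^*<\infty$ in (K), then $\sup_{t<T^*}\|a(t)\|_3=\infty$.
\end{enumerate}

\subsection*{Notation}
The dimension is three in Sections \ref{sec:bilinear}--\ref{sec:three} and two in Sections \ref{sec:point}--\ref{sec:two}. The two parts are independent. We write $\|\cdot\|_r$ for the norm of $L^r_x$ and $\|\cdot\|_{s,r}$ for that of $L^s_tL^r_x$. The letters $c$ and $C$ denote positive absolute constants which may change from line to line. Other dependences are shown by subscripts.

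\section{Bilinear bounds}\label{sec:bilinear}

Let $\mathbb P$ be the Leray projection. For a matrix field $F$ on $(0,T)\times\R^3$ set
\[
\B F(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\dv F(s)\,ds .
\]
The field $v=\B F$ is divergence free and solves $\partial_tv-\Delta v+\dv F+\nabla\pi=0$ with $\pi=R_iR_jF_{ij}$. The operator $\B$ is convolution with a kernel $K$ which satisfies
\begin{equation}\label{oseen}
|K(t,x)|\leq C(|x|+\sqrt t)^{-4};
\end{equation}
see \cite[Chapter 11]{LR}.

\begin{lem}\label{bilinear}
\begin{enumerate}
\item If $F\in L^\infty_tL^{3/2}_x$, then $\B F\in C([0,T];L^2)$ and $\B F(0)=0$.
\item For $r\in\{3,4\}$ we have
\[
\|\B(f\otimes h)\|_{4,r}+\|\B(h\otimes f)\|_{4,r}\leq C\|f\|_{\infty,3}\|h\|_{4,r}.
\]
\item If $F\in L^\infty_tL^{3/2}_x$ and $\chi\in C_c^\infty(\R\times\R^3)$, then $\chi\B F-\B(\chi F)\in L^\infty_tL^4_x$.
\end{enumerate}
\end{lem}

\begin{proof}
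By \eqref{oseen}, $\|K(t)\|_{6/5}\leq Ct^{-3/4}$, which is integrable on $(0,T)$. Young's inequality and the continuity of translation in $L^1_tL^{6/5}_x$ give (1).

For (2) we argue as in \cite{Mon}. Let $1/\rho=1/3+1/r$, so that $1<\rho<3$. The Sobolev inequality and maximal regularity for the heat equation \cite[Chapter 7]{LR} give
\[
\|\B F\|_{4,r}\leq C\|\nabla\B F\|_{4,\rho}\leq C\|F\|_{4,\rho}.
\]
Now apply H\"older's inequality.

For (3), note that $|\chi(t,x)-\chi(s,y)|\leq C_\chi(|x-y|+|t-s|^{1/2})$. The commutator is therefore dominated by convolution with $C_\chi(|x|+\sqrt t)^{-3}$. The $L^{12/7}_x$ norm of this function is $C_\chi t^{-5/8}$, and Young's inequality applies again.
\end{proof}

The next lemma replaces any hypothesis on the pressure. It is a simple form of the local decompositions studied by Wolf \cite{Wolf}.

\begin{lem}\label{local}
Let $u\in L^\infty_tL^3_x(Q)$ be a weak solution in the cylinder $Q=(0,T)\times B$, extended by zero. Set $v=\B(u\otimes u)$ and $g=u-v$. Then $g$ and $\nabla g$ belong to $L^\infty_\loc(Q)$. Moreover $v(t)\in L^3_\loc(B)$ for every $t\in(0,T)$.
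\end{lem}

\begin{proof}
In $Q$ we have $\dv g=0$ and $\iint g\cdot(\partial_t\varphi+\Delta\varphi)=0$ for divergence free test fields $\varphi$. Taking $\varphi=\curl\psi$ shows that $\curl g$ solves the heat equation, so it is smooth in $Q$. Since $-\Delta g=\curl\curl g$ and $g\in L^\infty_tL^2_x$, interior elliptic estimates give the first claim.

It follows that $v\in L^\infty_tL^3_x$ on compact subcylinders. As $v$ is continuous with values in $L^2$, Fatou's lemma extends this bound to every time.
\end{proof}

\section{Extra integrability}\label{sec:extra}

The following proposition is the counterpart of the extra decay results of \cite{CX,F}.

\begin{prop}\label{extra}
There is an absolute constant $\epsilon_1>0$ with the following property. Let $u\in L^\infty_tL^3_x(Q)$ be a weak solution in a cylinder $Q$. Suppose that $u=a+b$ in $Q$, where $\|a\|_{\infty,3}\leq\epsilon_1$ and $b\in L^4(Q)$. Then $u\in L^4_\loc(Q)$.
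\end{prop}

\begin{proof}
We may take $Q=(0,T)\times B$. Extend $u,a,b$ by zero, let $g$ be as in Lemma \ref{local}, and fix $\chi\in C_c^\infty(Q)$. The field $z=\chi u$ satisfies
\[
z=\B(a\otimes z)+f,\qquad f=\chi g+\big[\chi\B(u\otimes u)-\B(\chi\,u\otimes u)\big]+\B(b\otimes z).
\]
On $(0,T)\times\R^3$ consider the nested Banach spaces
\[
X_0=L^4_tL^3_x,\qquad X_1=X_0\cap L^4_tL^4_x .
\]
Each of the three terms of $f$ lies in $L^4_tL^4_x$, by Lemmas \ref{local} and \ref{bilinear}. Since $z\in X_0$, we also have $f=z-\B(a\otimes z)\in X_0$. Thus $f\in X_1$.

If $\epsilon_1$ is small, Lemma \ref{bilinear}(2) shows that $h\mapsto\B(a\otimes h)+f$ is a strict contraction of both $X_0$ and $X_1$. Its fixed point in $X_1$ is also a fixed point in $X_0$, where the only one is $z$. Hence $z\in X_1$.
\end{proof}

\begin{rmk}\label{rmk:two}
In dimension $n$, the proof of Lemma \ref{bilinear}(2) requires $1/n+1/r<1$. The larger space $X_0$ must contain the solution, so we need $r\leq n$. These conditions are compatible exactly when $n>2$.
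\end{rmk}

\section{An energy inequality}

We need the local energy inequality for the difference of two solutions.

\begin{lem}\label{energy}
Let $J\times B$ be a cylinder. On it, let $w,u\in L^\infty_tL^3_x\cap L^4_\loc$ be divergence free, let $G\in L^\infty_tL^{3/2}_x\cap L^2_\loc$ and $\pi\in L^\infty_tL^{3/2}_x$, and suppose that
\[
\partial_tw-\Delta w+\dv(w\otimes u+G)+\nabla\pi=0 .
\]
Then $\nabla w\in L^2_\loc$. If $\phi\in C_c^\infty(B)$ and $0\leq\phi\leq1$, then $\|\phi w\|_2^2$ is locally absolutely continuous on $J$, and
\begin{equation}\label{eq:energy}
\frac{d}{dt}\|\phi w\|_2^2+\|\nabla(\phi w)\|_2^2\leq\|\phi G\|_2^2+C\mathcal F_\phi,
\end{equation}
where
\[
\mathcal F_\phi=\int|\nabla\phi|^2|w|^2+|\nabla\phi||w|\big(|w||u|+|G|+|\pi|\big)\,dx .
\]
\end{lem}

\begin{proof}
The field $F=w\otimes u+G$ lies in $L^2_\loc$, and $-\Delta\pi=\partial_i\partial_jF_{ij}$. Interior elliptic estimates give $\pi\in L^2_\loc$. Thus, for $\chi\in C_c^\infty(J\times B)$, the field $\chi w$ solves a heat equation with right side in $L^2_tH^{-1}_x$. Consequently $\chi w\in L^2_tH^1_x$ and $\partial_t(\chi w)\in L^2_tH^{-1}_x$.

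We may therefore pair the equation with $\phi^2w$. This gives
\[
\frac12\frac d{dt}\|\phi w\|_2^2+\|\nabla(\phi w)\|_2^2=\int|\nabla\phi|^2|w|^2+F:\nabla(\phi^2w)+\pi\,w\cdot\nabla\phi^2\,dx .
\]
Since $\dv u=0$, we have $\int(w\otimes u):\nabla(\phi^2w)=\frac12\int|w|^2u\cdot\nabla\phi^2$. Finally,
\[
\int G:\nabla(\phi^2w)\leq\frac12\|\phi G\|_2^2+\frac12\|\nabla(\phi w)\|_2^2+\int|G||w||\nabla\phi| .\qedhere
\]
\end{proof}

\section{Conclusion of proof in dimension three}\label{sec:three}

The splitting required in Proposition \ref{extra} is supplied by the next result. We write $B_r$ for balls with a common center.

\begin{prop}\label{split}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $u,v,Q$ be as in Lemma \ref{local}, let $J\times B_{2r}$ be a cylinder with closure in $Q$, and set
\[
\mathcal T=\{t\in J:\|v(t)\|_{L^3(B_{2r})}\leq\epsilon_0\}.
\]
If $u\in L^4_\loc((J\setminus\mathcal T)\times B_{2r})$, then on $J\times B_{r/2}$ we can write $u=a+b$ with $\|a\|_{\infty,3}\leq\epsilon_1$ and $b\in L^4$.
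\end{prop}

By Fatou's lemma $\mathcal T$ is closed in $J$, so the hypothesis concerns an open set. We deduce the theorems before proving the proposition.

\begin{proof}[Proof of Theorem \ref{main3} using Proposition \ref{split}]
Let $v$ and $g$ be as in Lemma \ref{local}. Let $\Sigma$ be the set of points of $Q$ having no neighborhood on which $u\in L^4$. It is closed in $Q$, hence locally compact. Suppose that it is not empty.

For $m\geq1$ let
\[
\Sigma_m=\{(t,x)\in\Sigma:\|v(t)\|_{L^3(B(x,1/m))}\leq\epsilon_0\}.
\]
These sets are closed in $\Sigma$, by Fatou's lemma and the continuity of $v$ in $L^2$. They cover $\Sigma$, because $v(t)\in L^3_\loc(B)$ for every $t$. By Baire's theorem some $\Sigma_m$ has an interior point $(t_*,x_*)$ relative to $\Sigma$. Choose a cylinder $J\times B_{2r}$ centered at this point, with closure in $Q$, such that $4r<1/m$ and
\[
\Sigma\cap(J\times B_{2r})\subset\Sigma_m .
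\]
If $(t,x)$ lies in this intersection, then $B_{2r}\subset B(x,1/m)$, and so $t\in\mathcal T$. Hence $(J\setminus\mathcal T)\times B_{2r}$ does not meet $\Sigma$. Propositions \ref{split} and \ref{extra} now show that $u\in L^4$ near $(t_*,x_*)$, a contradiction.

Thus $u\in L^4_\loc(Q)$. Lemma \ref{energy}, applied on subcylinders with $w=v$ and $G=g\otimes u$, gives $\nabla v\in L^2_\loc$. Therefore $\nabla u\in L^2_\loc$. The last assertion of the theorem follows from (E1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cauchy}(1)]
A weak solution $u\in L^\infty_tL^3_x$ with initial value $u_0$ satisfies $u=e^{t\Delta}u_0+\B(u\otimes u)$, by \cite[Theorem 2.1]{FJR}. Let $a$ be the solution given by (K) with $a_0=u_0$, and let $T'<\min(T,T^*)$. Then $w=u-a$ satisfies
\[
w=\B(w\otimes u+a\otimes w).
\]
In particular $w\in C([0,T'];L^2)$ and $w(0)=0$. By Theorem \ref{main3}, Lemma \ref{energy} applies on every ball with $G=a\otimes w$.

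Since $a([0,T'])$ is compact in $L^3$, truncation writes $a$ as the sum of a bounded field and an arbitrarily small element of $L^\infty_tL^3_x$. By the Sobolev inequality,
\[
\|\phi G\|_2^2\leq\|\nabla(\phi w)\|_2^2+C_a\|w\|_2^2 .
\]
Take $\phi(x)=\phi_1(x/R)$, where $\phi_1=1$ near the origin. Then $\mathcal F_\phi=O(1/R)$ uniformly in time. Integrating \eqref{eq:energy} and letting $R\to\infty$ gives $\|w(t)\|_2^2\leq C_a\int_0^t\|w\|_2^2$, so $w=0$.

Hence $u=a$ up to time $\min(T,T^*)$. As $u$ is bounded in $L^3$, (E2) rules out $T^*<T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
For $t\in\mathcal T$ let $a(t)$ be $v(t)$ on $B_{2r}$ and zero elsewhere. Let $J_k=(t_k,t_k')$ be the components of $J\setminus\mathcal T$. At most one of them has $t_k=\inf J$, and on that one we set $a=0$.

For every other component, $t_k\in\mathcal T$. Multiply $v(t_k)$ by a cutoff and correct the divergence in $B_{2r}\setminus\overline{B_r}$ with Bogovskii's operator \cite[Section III.3]{Galdi}. This gives a divergence free field on $\R^3$ which equals $v(t_k)$ on $B_r$ and has $L^3$ norm at most $C\epsilon_0$. By scaling, $C$ does not depend on $r$. On $J_k$ let $a$ be the solution from (K) with this value at time $t_k$. If $\epsilon_0$ is small, then $a$ is now defined on all of $J$, and
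\[
\|a\|_{\infty,3}\leq C\epsilon_0\leq\epsilon_1 .
\]

Set $w=v-a$, so that $u=a+w+g$ with $g$ as in Lemma \ref{local}. On $J_k\times B_{2r}$ we have
\[
u\otimes u-a\otimes a=w\otimes u+G,\qquad G=a\otimes w+a\otimes g+g\otimes u .
\]
Lemma \ref{energy} applies there with $\pi=R_iR_j(u_iu_j-a_ia_j)$. Fix $\phi\in C_c^\infty(B_r)$ with $0\leq\phi\leq1$ and $\phi=1$ on $B_{r/2}$. Below, $M$ denotes constants which may depend on $u$, $\phi$ and the cylinder, but not on $k$ or $t$.

On $B_{2r}$ the fields $u,a,w$ are bounded in $L^3$, the fields $G,\pi$ in $L^{3/2}$, and $g$ in $L^\infty$, all uniformly in $k$ and $t$. Therefore
\[
\mathcal F_\phi\leq M,\qquad \|\phi G\|_2\leq\|a\|_3\|\phi w\|_6+M\leq C\epsilon_0\|\nabla(\phi w)\|_2+M .
\]
For small $\epsilon_0$, \eqref{eq:energy} becomes
\[
\frac d{dt}\|\phi w\|_2^2+\frac12\|\nabla(\phi w)\|_2^2\leq M\quad\text{on }J_k .
\]

If $t_k\in\mathcal T$, then $\|\phi w(t)\|_2\to0$ as $t\downarrow t_k$, because $v$ is continuous in $L^2$ and $a$ is continuous in $L^3$. Hence
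\[
\int_{J_k}\|\nabla(\phi w)\|_2^2\,dt\leq2M|J_k| .
\]
On the exceptional component the integral is finite, since $\|\phi w\|_2$ is bounded. On $\mathcal T$ we have $\phi w=0$. Summing over $k$ gives $\phi w\in L^2(J;L^6)$.

As $\|\phi w\|_4^4\leq\|\phi w\|_3^2\|\phi w\|_6^2$, it follows that $\phi w\in L^4$. We take $b=w+g$.
\end{proof}

\section{Moving point stresses}\label{sec:point}

We now turn to the plane. Let $\Sym$ be the space of symmetric trace free $2\times2$ matrices. We identify it with Euclidean $\R^2$ by means of the first row. For a symmetric matrix $F$, let $F^\circ\in\Sym$ be its trace free part. Put $A=\operatorname{diag}(1,-1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The $\Sym$-valued operators
\[
\D_1=\begin{pmatrix}-2\partial_1\partial_2&\partial_1^2-\partial_2^2\\ \partial_1^2-\partial_2^2&2\partial_1\partial_2\end{pmatrix},\qquad
\D_2=\begin{pmatrix}\partial_1^2-\partial_2^2&2\partial_1\partial_2\\ 2\partial_1\partial_2&\partial_2^2-\partial_1^2\end{pmatrix}
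\]
satisfy
\begin{equation}\label{potentials}
\dv\D_1f=\nabla^\perp\Delta f,\qquad\dv\D_2f=\nabla\Delta f .
\end{equation}
Their symbols at a frequency $k\neq0$ are orthogonal in $\Sym$, and each has length $|k|^2$.

In this section we work on $\T^2=(\R/2\pi\Z)^2$ with normalized measure, and we write
\[
[h]_r=\sup_{t\in\R}\|h(t)\|_{L^r(\T^2)} .
\]
Let $L$ be a large integer. No constant depends on $L$.

\begin{defn}
A field $H:\R\times\T^2\to\Sym$ is \emph{admissible} if it is bounded and continuous, and each $H(t)$ is a trigonometric polynomial of mean zero and of degree at most $2L$ in each variable. For such $H$, write $H=\D_1f+\D_2\Pi$ with $f$ and $\Pi$ of mean zero, and set
\[
\Theta(t)=\int_0^\infty e^{\tau\Delta}f(t-\tau)\,d\tau,\qquad \W H=\nabla^\perp\Delta\Theta .
\]
\end{defn}

The function $\Theta$ is $C^1$ in time, and $(\partial_t-\Delta)\Theta=f$. By \eqref{potentials}, $\W H$ is the Stokes flow driven by the force $\dv H$.

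\begin{lem}\label{linear}
If $H$ is admissible, then
\begin{gather}
[\W H]_2^2\leq C(\log L)[H]_1^2,\label{logbound}\\
\sum_{|\beta|\leq2}[\partial^\beta\Theta]_2+\sum_{|\beta|\leq3}[\partial^\beta\Theta]_1+\sum_{|\beta|\leq1}\big([\partial^\beta f]_1+[\partial^\beta\Pi]_1\big)\leq C[H]_1,\label{lower}
\end{gather}
where $\partial^\beta$ denotes spatial derivatives.
\end{lem}

\begin{proof}
The functions $f$ and $\Pi$ are obtained from $H$ by smooth multipliers which are homogeneous of degree $-2$. Hence $|\hat\Theta(t,k)|\leq C|k|^{-4}[H]_1$. Parseval's identity gives \eqref{logbound} and the $L^2$ bounds in \eqref{lower}.

Take a smooth multiplier which is homogeneous of degree $m$. Multiply it by $e^{-\tau|k|^2}$ and by a smooth cutoff to $|k|\sim2^j$. By scaling and periodization, the kernel of the product has $L^1$ norm at most $C2^{jm}e^{-c4^j\tau}$. Thus the $j$th dyadic piece of each remaining function in \eqref{lower} has $L^1$ norm at most $C2^{-j}[H]_1$. Now sum over $j\geq0$.
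\end{proof}

Let $\Phi_L\geq0$ be the Fej\'er kernel, with Fourier coefficients $(1-|j|/L)_+$. For a small absolute constant $\gamma>0$, set
\[
X(t)=\gamma\sum_{j\geq0}20^{-j}\cos(400^jt),\qquad \mu(t,x)=\Phi_L(x_1-X(t))\,\Phi_L(x_2).
\]
Then $\mu(t)$ is a probability density concentrated near the point $(X(t),0)$. The main fact of this section is that the logarithm in \eqref{logbound} survives in the trace free part of the Reynolds stress, at every time.

\begin{prop}\label{aniso}
Let $V=\W((1-\mu)A)$. There is an absolute constant $\kappa>0$ such that for all large $L$ and all $t\in\R$,
\[
\int_{\T^2}(V\otimes V)^\circ(t)\,dx=q(t)A,\qquad \kappa\log L\leq q(t)\leq C\log L .
\]
\end{prop}

This rests on the following property of the path.

\begin{lem}\label{path}
Let $t\in\R$ and $\rho\geq1$. Let $\tau,\tau'$ be independent random variables with density $\rho e^{-\rho\tau}$ on $(0,\infty)$, and put $Y=X(t-\tau)-X(t-\tau')$. Then
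\[
\E Y^2\geq c\gamma^2\rho^{-1},\qquad \E Y^4\leq C\gamma^4\rho^{-2}.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{aniso} using Lemma \ref{path}]
The upper bound follows from \eqref{logbound}. Let $c_k=(1-|k_1|/L)_+(1-|k_2|/L)_+$ and $k^\perp=(-k_2,k_1)$. For $H=(1-\mu)A$ and $k\neq0$ we have $\hat f(t,k)=-2k_1k_2|k|^{-4}c_ke^{-ik_1X(t)}$. Therefore
\[
\hat V(t,k)=ik^\perp\frac{2k_1k_2}{|k|^4}\,c_k\,m_k(t),\qquad m_k(t)=\int_0^\infty|k|^2e^{-|k|^2\tau}e^{-ik_1X(t-\tau)}\,d\tau .
\]
The factor $m_k$ is even in $k_2$. Hence $\int V_1V_2=0$, by Parseval's identity. So the integral in the statement equals $qA$, where
\[
q=\frac12\int(V_1^2-V_2^2)=2\sum_{k\neq0}\frac{k_1^2k_2^2}{|k|^8}\,c_k^2\,(k_2^2-k_1^2)\,|m_k|^2 .
\]

Take $\rho=|k|^2$ in Lemma \ref{path} and set $\Gamma_\rho(y)=\E\cos(\sqrt y\,Y)$. Then $|m_k|^2=\Gamma_\rho(k_1^2)$. Since $\sin\xi/\xi\geq1-\xi^2/6$, for $0<y\leq\rho$ we have
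\[
\Gamma_\rho'(y)\leq-\tfrac12\E Y^2+\tfrac y{12}\E Y^4\leq(-c\gamma^2+C\gamma^4)\rho^{-1}.
\]
Fix $\gamma$ so that the right side is a negative multiple of $\rho^{-1}$. Symmetrizing the sum in $k_1$ and $k_2$ gives
\begin{align*}
q&=\sum_{k\neq0}\frac{k_1^2k_2^2}{|k|^8}\,c_k^2\,(k_2^2-k_1^2)\big(\Gamma_{|k|^2}(k_1^2)-\Gamma_{|k|^2}(k_2^2)\big)\\
&\geq c\sum_{k\neq0}c_k^2\,\frac{k_1^2k_2^2(k_1^2-k_2^2)^2}{|k|^{10}} .
\end{align*}
In the sector $0<2k_1\leq k_2\leq3k_1$ with $k_2\leq L/2$, each term is at least $c|k|^{-2}$. The sum over this sector is at least $c\log L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{path}]
We have
\[
|X(t)-X(t')|\leq\gamma\sum_{j\geq0}20^{-j}\min(2,400^j|t-t'|)\leq C\gamma|t-t'|^{1/2},
\]
which gives the bound on $\E Y^4$.

For the lower bound, choose $j\geq1$ so that $\ell=2\pi\cdot400^{-j}$ lies in $(1/(400\rho),1/\rho]$. On $[0,\ell]$ the density of $\tau$ is at least $c/\ell$. Hence $\E Y^2$ is at least $c$ times the variance of $X$ for the uniform distribution on $[t-\ell,t]$.

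On this interval the terms of the series with index $i\geq j$ are orthogonal and have mean zero. Their sum has standard deviation at least $\gamma20^{-j}/\sqrt2$. The sum of the terms with $i<j$ has oscillation at most
\[
\gamma\ell\sum_{i<j}20^i\leq\frac{2\pi}{19}\,\gamma20^{-j}.
\]
Thus $X$ has standard deviation at least $\gamma20^{-j}/3$, and $\E Y^2\geq c\gamma^2\ell\geq c\gamma^2/\rho$.
\end{proof}

\section{Reducing the stress}

\begin{defn}
A \emph{Stokes pair} $(w,H)$ supported in a compact set of $\R\times\R^2$ consists of a divergence free field $w$ and an $\Sym$-valued field $H$ such that
\[
\partial_tw-\Delta w+\nabla p=\dv H
\]
for some $p$, where $w$, $H$ and $p$ are continuous and supported in that set.
\end{defn}

This class is invariant under sums and under rotations of $\R^2$. The goal of this section is to cancel a fixed fraction of a stress which has constant direction.

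\begin{prop}\label{step}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $E_0\in\Sym\setminus\{0\}$ and $\eta>0$, and let $a\in C_c^\infty(\R\times\R^2)$ satisfy $0\leq a\leq1$. There is a Stokes pair $(w,H)$ supported in $\supp a$ such that, at every time,
\begin{align}
\|aE_0+H+(w\otimes w)^\circ\|_1&\leq|E_0|\int(a-c_0a^2)\,dx+\eta,\label{step1}\\
\|w\|_2^2&\leq C|E_0|\int a\,dx+\eta,\label{step2}\\
\|w\|_1&\leq\eta.\label{step3}
\end{align}
\end{prop}

We first localize the periodic flows of Section \ref{sec:point}. For $h$ on $\R\times\T^2$ and $\lambda\geq1$, write $h_\lambda(t,x)=h(\lambda^2t,\lambda x)$. If $b\in C_c^\infty(\R\times\R^2)$ is nonnegative, then summing over the period cells of $h_\lambda$ gives, at every time,
\begin{equation}\label{average}
\int_{\R^2}b\,|h_\lambda|\,dx\leq\Big(\int_{\R^2}b\,dx+\frac{C_b}\lambda\Big)[h]_1 .
\end{equation}

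\begin{lem}\label{cutoff}
Let $H$ be admissible, $b\in C_c^\infty(\R\times\R^2)$ and $\lambda\geq1$. There is a Stokes pair $(\tilde w,\tilde H)$ supported in $\supp b$ such that
\begin{align*}
\|\tilde H-\lambda^2bH_\lambda\|_{\infty,1}+\|\tilde w\|_{\infty,1}&\leq C_b\lambda[H]_1,\\
\|\tilde w-\lambda b(\W H)_\lambda\|_{\infty,2}&\leq C_b[H]_1 .
\end{align*}
\end{lem}

\begin{proof}
Put $\Psi=\lambda^{-2}b\,\Theta_\lambda$ and
\[
\tilde w=\nabla^\perp\Delta\Psi,\qquad\tilde H=\D_1(\partial_t-\Delta)\Psi+\D_2(b\Pi_\lambda).
\]
By \eqref{potentials} this is a Stokes pair, with $p=\Delta(b\Pi_\lambda)$. We have
\[
(\partial_t-\Delta)\Psi=bf_\lambda-2\lambda^{-1}\nabla b\cdot(\nabla\Theta)_\lambda+\lambda^{-2}(\partial_tb-\Delta b)\Theta_\lambda .
\]
Leibniz's rule then gives, on $\supp b$,
\begin{align*}
|\tilde H-\lambda^2bH_\lambda|+|\tilde w|&\leq C_b\lambda\Big(\sum_{|\beta|\leq1}\big(|\partial^\beta f|+|\partial^\beta\Pi|\big)+\sum_{|\beta|\leq3}|\partial^\beta\Theta|\Big)_\lambda,\\
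|\tilde w-\lambda b(\W H)_\lambda|&\leq C_b\Big(\sum_{|\beta|\leq2}|\partial^\beta\Theta|\Big)_\lambda .
\end{align*}
The lemma follows from \eqref{lower} and \eqref{average}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
After a rotation, $E_0=-\sigma A$ with $\sigma=|E_0|$. Let $\theta\in(0,1)$ be a small absolute constant, to be fixed below, and set
\[
s=\frac\theta{\log L},\qquad\lambda=\Big(\frac\sigma s\Big)^{1/2}.
\]
We will let $L\to\infty$. Then $\lambda\to\infty$ and $\lambda s=\sigma/\lambda\to0$. All terms $o(1)$ below are uniform in time.

With $V$ and $q$ as in Proposition \ref{aniso}, define
\[
H^1=s(1-\mu)A,\qquad H^2=s^2\big(q\mu A-(V\otimes V)^\circ\big).
\]
The first field moves the constant stress onto the point. The second moves the Reynolds stress of the resulting flow onto the same point. Both are admissible, since $H^2$ has mean zero by the definition of $q$.

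Let $W^1=\W H^1=sV$ and $W^2=\W H^2$. By \eqref{logbound} and Proposition \ref{aniso},
\begin{equation}\label{sizes}
[H^1]_1\leq2s,\quad[W^1]_2^2\leq C\theta s,\quad[H^2]_1\leq C\theta s,\quad[W^2]_2^2\leq C\theta^3s .
\end{equation}
If $\theta$ is small, we also have $\kappa\theta\leq sq(t)\leq1$.

Apply Lemma \ref{cutoff} to $H^1$ with $b=a$ and to $H^2$ with $b=a^2$. Let $(w,H)$ be the sum of the two pairs. Then $\|w\|_1=o(1)$, and
\begin{align*}
w&=\lambda(aW^1_\lambda+a^2W^2_\lambda)+o(1)\quad\text{in }L^2,\\
H&=\lambda^2(aH^1_\lambda+a^2H^2_\lambda)+o(1)\quad\text{in }L^1 .
\end{align*}
Since $\lambda^2s=\sigma$, \eqref{average} and \eqref{sizes} give \eqref{step2} and \eqref{step3} for large $L$.

Next, $E_0=-\lambda^2sA$. So, up to $o(1)$ in $L^1$,
\begin{multline*}
aE_0+H+(w\otimes w)^\circ=-\sigma(a-a^2sq_\lambda)\mu_\lambda A\\
+\lambda^2a^3(W^1\otimes W^2+W^2\otimes W^1)^\circ_\lambda+\lambda^2a^4(W^2\otimes W^2)^\circ_\lambda .
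\end{multline*}
The right side has norm at most
\[
\sigma(a-\kappa\theta a^2)\mu_\lambda+C\lambda^2a^2\big(|W^1||W^2|+|W^2|^2\big)_\lambda .
\]
Here $[\mu]_1=1$, and $[\,|W^1||W^2|+|W^2|^2\,]_1\leq C\theta^2s$ by \eqref{sizes}. Therefore \eqref{average} yields
\[
\|aE_0+H+(w\otimes w)^\circ\|_1\leq\sigma\int\big(a-\kappa\theta a^2+C\theta^2a^2\big)\,dx+o(1).
\]
Fix $\theta$ so that $C\theta\leq\kappa/2$. For large $L$ this proves \eqref{step1} with $c_0=\kappa\theta/2$.
\end{proof}

\section{Conclusion of proof in dimension two}\label{sec:two}

Shrinking $Q$, we may assume that $U$ is bounded, and it then suffices to find $z$ supported in $\overline Q$.

Call $(z,E)$ a \emph{subsolution} if $z$ is divergence free, $E$ is $\Sym$-valued, and
\[
\partial_tz-\Delta z+\dv(U\otimes z+z\otimes U+z\otimes z)+\nabla p=\dv E
\]
for some $p$, where $z$, $E$ and $p$ are continuous and compactly supported in $Q$. If $(w,H)$ is a Stokes pair supported in $Q$, then $z+w$ is again a subsolution, with stress
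\begin{equation}\label{update}
E+H+(w\otimes w)^\circ+\big((U+z)\otimes w+w\otimes(U+z)\big)^\circ .
\end{equation}
The traces are absorbed by the pressure.

\begin{prop}\label{iterate}
Let $\delta,\eta>0$, and let $(z,E)$ be a subsolution with $\|E\|_{\infty,1}\leq\delta$. There is a subsolution $(z',E')$ with
\[
\|E'\|_{\infty,1}\leq(1-c_0/8)\delta,\qquad\|z'-z\|_{\infty,2}^2\leq C\delta,\qquad\|z'-z\|_{\infty,1}\leq\eta .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main2} using Proposition \ref{iterate}]
Choose $\Psi\in C_c^\infty(Q)$ such that $z_0=\nabla^\perp\Delta\Psi$ is not zero. Then $(z_0,\D_1(\partial_t-\Delta)\Psi)$ is a Stokes pair. Adding it to the subsolution $(0,0)$ gives a subsolution $(z_0,E^0)$. Let $\delta>0$ be a bound for $\|E^0\|_{\infty,1}$. Multiplying $\Psi$ by a small constant, we can make $\delta$ and $\|z_0\|_{\infty,2}$ as small as we wish.

Apply Proposition \ref{iterate} repeatedly, with tolerances $\eta_k$ whose sum is less than $\|z_0\|_{\infty,1}$. We obtain subsolutions $(z_k,E^k)$ such that
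\[
\|E^k\|_{\infty,1}\leq(1-c_0/8)^k\delta,\qquad\|z_{k+1}-z_k\|_{\infty,2}^2\leq C(1-c_0/8)^k\delta .
\]
Hence $z_k$ converges in $C(\R;L^2)$ to a divergence free field $z$ supported in $\overline Q$, with $\|z-z_0\|_{\infty,2}\leq C\delta^{1/2}$. Also $\|z-z_0\|_{\infty,1}<\|z_0\|_{\infty,1}$, so $z\neq0$.

Finally, pair the equation for $z_k$ with a field $\varphi$ which is smooth and divergence free near $\overline Q$. The pressure drops out, because it has compact support. Letting $k\to\infty$ gives \eqref{zeq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iterate}]
Let $h>0$ be small, and choose $\tilde E\in C_c^\infty(Q;\Sym)$ with $|E-\tilde E|\leq h$. Let $\{\zeta_\alpha\}_{\alpha\in h\Z^2}$ be a smooth nonnegative partition of unity on $\Sym=\R^2$, with $\zeta_\alpha$ supported in the open square of side $2h$ centered at $\alpha$. At most four of these functions are nonzero at any point, so $\sum_\alpha\zeta_\alpha^2\geq1/4$.

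Let $\alpha_1,\dots,\alpha_N$ be the nonzero lattice points for which $a_j=\zeta_{\alpha_j}(\tilde E)$ does not vanish identically. Then $a_j\in C_c^\infty(Q)$. At every point of $Q$,
\begin{equation}\label{partition}
\Big|E-\sum_ja_j\alpha_j\Big|\leq Ch,\quad\sum_j|\alpha_j|a_j\leq|E|+Ch,\quad\sum_j|\alpha_j|a_j^2\geq\frac{|E|}4-Ch .
\end{equation}

Construct Stokes pairs $(w_j,H_j)$ one after another, by applying Proposition \ref{step} to $\alpha_j$ and $a_j$ with tolerance
\[
\frac hN\Big(1+\sup_Q\big(|U|+|z|+|w_1|+\dots+|w_{j-1}|\big)\Big)^{-1}.
\]
Add them to $(z,E)$ in this order, using \eqref{update}, and call the result $(z',E')$. By \eqref{step3}, $\|z'-z\|_{\infty,1}\leq h$. For the same reason, the products of $w_j$ with $U$, $z$ and the earlier $w_i$ have total $L^1$ norm at most $Ch$.

Thus \eqref{step1}, \eqref{step2} and \eqref{partition} give, at every time,
\begin{align*}
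\|E'\|_1&\leq\sum_j\|a_j\alpha_j+H_j+(w_j\otimes w_j)^\circ\|_1+C_Qh\leq(1-c_0/4)\|E\|_1+C_Qh,\\
\|z'-z\|_2^2&\leq\sum_j\|w_j\|_2^2+Ch\leq C\|E\|_1+C_Qh .
\end{align*}
It remains to choose $h$ small in terms of $\delta$, $\eta$ and $Q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} T.~Barker and C.~Prange. Localized smoothing for the Navier--Stokes equations and concentration of critical norms near singularities. \emph{Arch. Ration. Mech. Anal.}, 236, 2020.

\bibitem{BK} H.~Brezis and T.~Kato. Remarks on the Schr\"odinger operator with singular complex potentials. \emph{J. Math. Pures Appl.}, 58, 1979.

\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. Preprint, 2024.

\bibitem{BV} T.~Buckmaster and V.~Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.}, 189, 2019.

\bibitem{CL22} A.~Cheskidov and X.~Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.}, 229, 2022.

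\bibitem{CL23} A.~Cheskidov and X.~Luo. $L^2$-critical nonuniqueness for the 2D Navier--Stokes equations. \emph{Ann. PDE}, 9, 2023.

\bibitem{CX} M.~Christ and Q.~Xue. Smoothness of extremizers of a convolution inequality. \emph{J. Math. Pures Appl.}, 97, 2012.

\bibitem{CP} M.~P. Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. Preprint, 2025.

\bibitem{DS} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.}, 170, 2009.

\bibitem{ESS} L.~Escauriaza, G.~Seregin, and V.~\v Sver\'ak. $L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness. \emph{Russian Math. Surveys}, 58, 2003.

\bibitem{FJR} E.~B. Fabes, B.~F. Jones, and N.~M. Rivi\`ere. The initial value problem for the Navier--Stokes equations with data in $L^p$. \emph{Arch. Rational Mech. Anal.}, 45, 1972.

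\bibitem{F} T.~C. Flock. Smoothness of extremizers for certain inequalities of the Radon transform. arXiv:2508.00783, 2025.

\bibitem{FLT} G.~Furioli, P.~G. Lemari\'e-Rieusset, and E.~Terraneo. Unicit\'e dans $L^3(\R^3)$ et d'autres espaces fonctionnels limites pour Navier--Stokes. \emph{Rev. Mat. Iberoamericana}, 16, 2000.

\bibitem{Galdi} G.~P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Springer, second edition, 2011.

\bibitem{GKP} I.~Gallagher, G.~S. Koch, and F.~Planchon. A profile decomposition approach to the $L^\infty_t(L^3_x)$ Navier--Stokes regularity criterion. \emph{Math. Ann.}, 355, 2013.

\bibitem{JS} H.~Jia and V.~\v Sver\'ak. Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions. \emph{Invent. Math.}, 196, 2014.

\bibitem{Kato} T.~Kato. Strong $L^p$-solutions of the Navier--Stokes equation in $\R^m$, with applications to weak solutions. \emph{Math. Z.}, 187, 1984.

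\bibitem{KS} H.~Kozono and H.~Sohr. Remark on uniqueness of weak solutions to the Navier--Stokes equations. \emph{Analysis}, 16, 1996.

\bibitem{LR} P.~G. Lemari\'e-Rieusset. \emph{Recent Developments in the Navier--Stokes Problem}. Chapman \& Hall/CRC, 2002.

\bibitem{LP} J.-L. Lions and G.~Prodi. Un th\'eor\`eme d'existence et unicit\'e dans les \'equations de Navier--Stokes en dimension 2. \emph{C. R. Acad. Sci. Paris}, 248, 1959.

\bibitem{LM} P.-L. Lions and N.~Masmoudi. Uniqueness of mild solutions of the Navier--Stokes system in $L^N$. \emph{Comm. Partial Differential Equations}, 26, 2001.

\bibitem{LQ} T.~Luo and P.~Qu. Non-uniqueness of weak solutions to 2D hypoviscous Navier--Stokes equations. \emph{J. Differential Equations}, 269, 2020.

\bibitem{Mon} S.~Monniaux. Uniqueness of mild solutions of the Navier--Stokes equation and maximal $L^p$-regularity. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 328, 1999.

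\bibitem{NiS} W.-M. Ni and P.~Sacks. Singular behavior in nonlinear parabolic equations. \emph{Trans. Amer. Math. Soc.}, 287, 1985.

\bibitem{Ter} E.~Terraneo. Non-uniqueness for a critical non-linear heat equation. \emph{Comm. Partial Differential Equations}, 27, 2002.

\bibitem{Wolf} J.~Wolf. On the local pressure of the Navier--Stokes equations and related systems. \emph{Adv. Differential Equations}, 22, 2017.

\end{thebibliography}

\end{document}
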